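\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Stabilizer Rigidity without Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study irreducible actions of $G_1\times G_2$, where $G_1$ is a simple algebraic group over a local field and $G_2$ is an arbitrary locally compact second countable group. Hartman and Tamuz showed that an irreducible invariant random subgroup is co-amenable in a normal subgroup; we show that it is co-finite there. Hence every faithful irreducible action is essentially free or essentially transitive. This proves the Stuck--Zimmer conjecture for all higher rank semi-simple Lie groups, and its analogue for products over local fields of any characteristic.
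\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An \emph{invariant random subgroup} (IRS) of a locally compact second countable (lcsc) group $G$ is a random closed subgroup whose law is preserved by conjugation~\cite{AGV}. The stabilizer of a random point in a probability measure preserving (pmp) action is an IRS, and every IRS is obtained in this way~\cite[\S2]{ABB}.

A pmp action of $G_1\times G_2$ is \emph{irreducible} if each factor acts ergodically. For a semi-simple group one asks that every non-central closed normal subgroup act ergodically. An IRS is irreducible if the conjugation action on its law is. A closed subgroup $H\le G$ is \emph{co-finite} if $G/H$ carries an invariant probability measure, and \emph{co-amenable} if it carries an invariant mean; the latter is equivalent to the existence of almost invariant vectors in $L^2(G/H)$~\cite{Ey}. Properties of an IRS are always meant to hold almost surely.

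Our starting point is the following theorem, which rests on the intermediate factor theorem of Bader and Shalom~\cite{BS}.

\begin{theorem}[Hartman--Tamuz {\cite[Theorem 1]{HT}}]\label{thm:HT}
Every irreducible IRS of an lcsc group $G_1\times G_2$ is co-amenable in $N_1\times N_2$, for some closed normal subgroups $N_i\lhd G_i$.
\end{theorem}

Property (T) turns co-amenability into co-finiteness. The Stuck--Zimmer conjecture (\cite[p.~731]{SZ}, \cite[Conjecture 5.3]{Ge}) predicts that for semi-simple Lie groups of higher rank the same conclusion holds without property (T). Machado and Yifrach~\cite{MY} recently confirmed this when one factor is locally isomorphic to $SL_2(\R)$. In this paper we prove the conjecture in full. In fact only one factor needs to be algebraic, and it may be defined over any local field.

By a \emph{simple algebraic group} we mean a group $\bG(k)^+$, where $k$ is a local field, $\bG$ is a connected adjoint $k$-simple $k$-isotropic group, and $\bG(k)^+$ is the subgroup generated by the unipotent radicals of the parabolic $k$-subgroups. For archimedean $k$ these are the connected non-compact simple Lie groups with trivial center.

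\begin{maintheorem}\label{thm:product}
Let $G_1$ be a simple algebraic group, let $G_2$ be any lcsc group, and let $K$ be an irreducible IRS of $G_1\times G_2$. Then $K$ is co-finite in $N_1\times N_2$, for some closed normal subgroups $N_i\lhd G_i$.

More precisely, either $K=N_1\times N_2$, or $N_1=G_1$ and there is a closed normal subgroup $M\lhd G_2$, contained in $K$, such that $K/M$ is a lattice in $G_1\times(N_2/M)$.
\end{maintheorem}

\begin{maintheorem}\label{thm:lie}
Let $G$ be a connected semi-simple Lie group of real rank at least two, with finite center and without compact factors. Then every irreducible IRS of $G$ is a fixed normal subgroup or a lattice.
\end{maintheorem}

Theorem~\ref{thm:lie} covers the remaining cases of the conjecture, such as $SL_2(\mathbb C)\times SL_2(\mathbb C)$ and $SO(n,1)^\circ\times SU(m,1)$ with $n\ge3$, $m\ge2$. We do not know whether Theorem~\ref{thm:product} extends to products of two non-algebraic simple groups, for instance groups of tree automorphisms.

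Both theorems follow from a spectral gap. Call a closed subgroup of $G_1\times G_2$ \emph{skew} if it meets each factor trivially and projects densely to each factor.

\begin{maintheorem}\label{thm:gap}
Let $G_1$ be a simple algebraic group of rank one and let $G_2$ be lcsc. If $G_1\times G_2\curvearrowright(X,m)$ is an ergodic pmp action with skew stabilizers, then $G_2$ has no almost invariant vectors in $L^2_0(X)$.
\end{maintheorem}

The proof compares two bounds on the probability that a $G_2$-random walk of length $\log(1/\delta)$ returns to its starting point, up to an error $\delta$ in the $G_1$-direction. Conjugation invariance of the stabilizers shows that this probability is at most $\delta^a$ for a fixed $a>0$ (Section~\ref{sec:small}). On the other hand, from $G_2$-almost invariant functions we build a vector-valued function that is still almost invariant, and takes nearly orthogonal values at nearby points of a $G_1$-orbit, down to scale $\delta$ (Section~\ref{sec:separate}). It is a tensor product of $G_1$-translates, and the essential point is that the number of factors is bounded independently of the action. Together with Theorem~\ref{thm:HT}, this forces the return probability to be larger than $\delta^a$ (Section~\ref{sec:gap}).

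\subsection{Applications}

For actions, Theorem~\ref{thm:product} takes the following form.

\begin{corollary}\label{cor:product}
Let $G_1$ be a simple algebraic group and let $G_2$ be lcsc. A faithful irreducible pmp action of $G_1\times G_2$ is either essentially free, or essentially transitive with lattice stabilizers.
\end{corollary}

\begin{corollary}[The Stuck--Zimmer conjecture]\label{cor:SZ}
Let $G$ be as in Theorem~\ref{thm:lie}. A faithful irreducible pmp action of $G$ is either essentially free, or essentially transitive with lattice stabilizers.
\end{corollary}

\begin{corollary}\label{cor:local}
The conclusions of Theorem~\ref{thm:lie} and Corollary~\ref{cor:SZ} hold for $G=\prod_{i=1}^n\bG_i(k_i)$, where $n\ge2$, the $k_i$ are local fields of arbitrary characteristic, and each $\bG_i$ is simply connected, almost $k_i$-simple and $k_i$-isotropic.
\end{corollary}

For lattices the gap in Theorem~\ref{thm:gap} is uniform. Call a probability measure on a unimodular group \emph{admissible} if it equals $\mu_0*\mu_0$, where $\mu_0$ is a symmetric probability measure with a continuous compactly supported density.

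\begin{corollary}\label{cor:uniform}
Let $G_1$ be a simple algebraic group of rank one and let $\rho<1$. There is $\eps_0>0$ with the following property. If $G_2$ is a unimodular lcsc group, $\mu$ is an admissible measure on $G_2$ of norm at most $\rho$ on $L^2(G_2)$, and $\Gamma$ is a skew lattice in $G=G_1\times G_2$, then $\mu$ has norm at most $1-\eps_0$ on $L_0^2(G/\Gamma)$.
\end{corollary}

\subsection{Related work}

Stuck and Zimmer~\cite{SZ} proved Corollary~\ref{cor:SZ} for groups with property (T). Bader and Shalom~\cite{BS} treated products of groups with property (T), and Levit~\cite{Le} treated such groups over local fields. Hartman and Tamuz~\cite{HT} and Creutz~\cite{Cr} showed that one factor with property (T) is enough. Bader, Gelander and Levit~\cite{BGL} dispensed with property (T) under a stronger irreducibility hypothesis. For actions of lattices, the non-uniform case is due to Dogon, Glasner, Gorfine, Hanany and Levit~\cite{DGGHL}.

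The closest work is that of Machado and Yifrach~\cite{MY}. They prove the conjecture for actions of irreducible lattices in real groups, and Corollary~\ref{cor:SZ} in the presence of an $SL_2(\R)$ factor. They too start from Theorem~\ref{thm:HT} and translate $G_2$-almost invariant vectors by $G_1$. They then use local spectral gap~\cite{BISG} for the projected stabilizers, which requires escape-from-subgroups estimates that are not available for general rank one factors. We use neither local spectral gap, nor product theorems, nor arithmeticity.

Playing a count of group elements against a lower bound on multiplicity is the strategy of Sarnak and Xue~\cite{SX}. Kelmer and Sarnak~\cite{KS} used it to obtain a strong spectral gap for irreducible cocompact lattices in $PSL_2(\R)^d$. Section~\ref{sec:small} uses the polynomial non-divergence technique of Dani and Margulis~\cite{DM}. Lemma~\ref{lem:decay} is a quantitative Mautner argument; for related bounds on horocycle averages, with exponents independent of the spectral gap, see Tanis and Vishe~\cite{TV}.

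\section{Simple algebraic groups}\label{sec:alg}

Throughout, $G=G_1\times G_2$ and $G_1=\bG(k)^+$. By restriction of scalars we may assume that either $k=\R$, or $k$ is non-archimedean and $\bG$ is absolutely simple. The absolute value on $k$ is the normalized one. We write $\vol$ for Haar measures, $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

We use the following standard facts (see \cite[Chapter I]{Ma}, \cite{HM}, \cite{BHV}). The group $G_1$ is simple, unimodular and closed in $\bG(k)$, and its open subgroups are Zariski dense. It has property (T) if its rank is at least two. It has the Howe--Moore property: in a unitary representation without invariant vectors, no unbounded subgroup fixes a non-zero vector.

Embed $G_1$ in $GL(\fg)$ by the adjoint representation, fix a norm on $\fg$, and put
\[
 |g|=\max(\|g-1\|,\|g^{-1}-1\|),\qquad B_r=\{g\in G_1:|g|\le r\},\qquad D=(\dim\fg)^2 .
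\]
For $r\le R\lesssim1$, any subset $E\subset B_R$ is covered by $O((R/r)^D)$ sets $B_rg$ with $g\in E$, since this is so for balls in $\mathrm{End}(\fg)$. In particular
\begin{equation}\label{eq:vol}
 \vol(B_R)\lesssim(R/r)^D\vol(B_r),\qquad \vol(B_r)\gtrsim r^D .
\end{equation}

The highest relative root gives a $k$-homomorphism $SL_2\to\bG$~\cite[Th\'eor\`eme 7.2]{BoT}. Let $u(s)$, $u^-(r)$ and $h(t)$ denote the images in $G_1$ of
\[
 \begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
 \begin{pmatrix}1&0\\r&1\end{pmatrix},\qquad
 \begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}.
\]
The torus $h$ grades $\fg$ with weights in $\{-2,\dots,2\}$. Let $W$ be the space of weight $2$. The highest root subgroup is a vector group: it is the image of an algebraic isomorphism $\zeta$ from $(W,+)$, whose derivative is the identity, with
\[
 h(t)\zeta(z)h(t)^{-1}=\zeta(t^2z),\qquad u(s)=\zeta(sz_0)\quad\text{for some }z_0\in W.
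\]
By the grading, conjugation by $\zeta(z)$ on $\mathrm{End}(\fg)$ is a polynomial in $z$ of degree at most $4$. Thus
\begin{equation}\label{eq:conj}
 |\zeta(z)g\zeta(z)^{-1}|\lesssim(1+\|z\|)^4|g| .
\end{equation}

The next lemma says that a small element, magnified by $h$, looks like a translation along $W$.

\begin{lemma}\label{lem:chart}
Suppose that $G_1$ has rank one. There are $c_1,\dots,c_p\in G_1$, and a decomposition $g=\sigma(g)\zeta(\ell(g))$ of all $g\in G_1$ near $e$, such that:
\begin{enumerate}
\item $|h(\tau)\sigma(g)h(\tau)^{-1}|\lesssim|\tau||g|$ whenever $|\tau|\ge1$ and $|\tau||g|$ is small enough;
\item $\|\ell(g)\|\lesssim|g|\lesssim\max_i\|\ell(c_igc_i^{-1})\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use the big cell $U^-LU^+$ determined by $h$, where $L$ is the centralizer of $h$. Choose coordinates on $U^\pm$ that are homogeneous for conjugation by $h$, and analytic coordinates on $L(k)$ near $e$. Let $\ell(g)\in W$ be the coordinate of weight $2$. By homogeneity, right multiplication by $\zeta(z)$ adds $z$ to $\ell$ and fixes the other coordinates. So the coordinates of $\sigma(g)=g\zeta(\ell(g))^{-1}$ are $O(|g|)$, and those of weight $2$ vanish. This gives (1) and the first half of (2).

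The derivative of $\ell$ at $e$ is the projection $\pr_W\colon\fg\to W$. For the second half of (2) it therefore suffices to show that
\[
 \mathfrak m=\{Y\in\fg:\pr_W(\Ad(c)Y)=0\text{ for all }c\in G_1\}
\]
is zero. By Zariski density, $\mathfrak m$ is a proper $\bG$-submodule. In characteristic zero $\fg$ is simple, and we are done.

In positive characteristic, extend scalars to $\bar k$, fix a maximal torus containing $h$, and suppose that $\mathfrak m\ne0$. Then $\mathfrak m$ contains a root space. Indeed, otherwise it contains a non-zero toral element $H$. As $\bG$ is adjoint, $d\alpha(H)\ne0$ for some root $\alpha$, and applying the root group of $\alpha$ to $H$ produces a root vector in $\mathfrak m$. Using the Weyl group, $\mathfrak m$ contains all root spaces of some length. But $W$ contains a root space of each length, a contradiction. This last fact is clear when there is one root length. By Tits's tables~\cite{Ti}, the only other groups of rank one over a non-archimedean local field are the quaternionic forms of $C_2$ and $C_3$, for which the roots in $W$ are $2e_1$, $e_1+e_2$ and $2e_2$.
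\end{proof}

\section{Stabilizer elements near the identity}\label{sec:small}

Let $G\curvearrowright(X,m)$ be a pmp action on a standard Borel space, and write $\Gamma_x$ for the stabilizer of $x$ and $\gamma=(\gamma_1,\gamma_2)$ for its elements. In this section we assume that $\Gamma_x$ almost surely meets both factors trivially. The rank of $G_1$ is arbitrary.

\subsection{Polynomial divergence}

The conjugates of $u(k)$ generate $G_1$, and commuting with a subgroup is a linear condition on a matrix. So there is a finite set $\cU$ of conjugates of $u$ such that each $g\ne e$ in $G_1$ fails to commute with some $u'\in\cU$. For such $g$ and $u'$,
\[
 Q(s)=|u'(s)gu'(-s)|
\]
is the norm of a non-constant polynomial map of degree at most $4$. By Lagrange interpolation (see~\cite[\S2]{KT}), every ball $J\subset k$ satisfies
\begin{equation}\label{eq:good}
 \vol\{s\in J:Q(s)\le r\}\lesssim\big(r/\sup\nolimits_JQ\big)^{1/4}\vol(J).
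\end{equation}
In particular, enlarging $J$ by a bounded factor increases $\sup_JQ$ by a bounded factor. As $Q$ is continuous and proper, there is a constant $R$, depending only on $G_1$ and $\cU$, such that
\begin{equation}\label{eq:ball}
 \text{if }Q(s_0)\le1,\text{ then }2\le\sup\nolimits_JQ\le R\text{ for some ball $J$ centered at }s_0 .
\end{equation}

For a Borel set $Y\subset X$, let $Y^*$ be the set of $x$ such that
\[
 \vol\{s\in J:u'(s)x\in Y\}\ge\tfrac12\vol(J)
\]
for all $u'\in\cU$ and all balls $J$ centered at $0$. The maximal ergodic inequality for actions of $k$ gives
\begin{equation}\label{eq:max}
 m(X\setminus Y^*)\lesssim m(X\setminus Y).
\end{equation}

\begin{lemma}\label{lem:discrete}
$\Gamma_x$ is almost surely discrete.
\end{lemma}

\begin{proof}
By \eqref{eq:good} there is $r_0>0$ such that $Q>r_0$ on more than half of any ball as in \eqref{eq:ball}. For a compact identity neighborhood $V\subset G_2$, let $E_V$ be the set of $x$ for which some $\gamma\in\Gamma_x$ has $r_0\le|\gamma_1|\le R$ and $\gamma_2\in V$. Since $\Gamma_x$ is closed and meets $G_1$ trivially, $m(E_V)\to0$ as $V$ shrinks to $\{e\}$.

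Suppose that $\Gamma_x$ contains $\gamma\in B_1\times V$ with $\gamma_1\neq e$. Choose $u'\in\cU$ not commuting with $\gamma_1$, and $J$ as in \eqref{eq:ball} with $s_0=0$. Conjugation by $u'(s)$ does not change $\gamma_2$, so $u'(s)x\in E_V$ for more than half of the $s\in J$. Thus $x\notin(X\setminus E_V)^*$. By \eqref{eq:max}, such $x$ form a set of measure $O(m(E_V))$. Hence almost every $x$ admits a $V$ with $\Gamma_x\cap(B_1\times V)\subset G_2$, and this intersection is then trivial.
\end{proof}

We may now discard an invariant null set and assume that all stabilizers are discrete.

\begin{lemma}\label{lem:count}
For every Borel set $Y\subset X$, every Borel function $\phi\ge0$ on $G_2$ and every $0<r\le1$,
\[
 \int_{Y^*}\sum_{\substack{\gamma\in\Gamma_x\\0<|\gamma_1|\le r}}\phi(\gamma_2)\,dm(x)
 \lesssim r^{1/4}\int_Y\sum_{\substack{\gamma\in\Gamma_x\\|\gamma_1|\le R}}\phi(\gamma_2)\,dm(x),
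\]
with a constant independent of $Y$, $\phi$ and $r$.
\end{lemma}

\begin{proof}
Fix $u'\in\cU$. Consider the space of pairs $y=(x,\gamma)$ such that $\gamma\in\Gamma_x$ and $\gamma_1$ does not commute with $u'$. Let $\tilde m$ be the measure on it obtained by integrating $\sum_\gamma\phi(\gamma_2)\delta_{(x,\gamma)}$ against $m$. It is preserved by the flow $s\cdot(x,\gamma)=(u'(s)x,\,u'(s)\gamma u'(-s))$. Put
\[
 A=\{x\in Y^*,\ |\gamma_1|\le r\},\qquad A'=\{x\in Y,\ |\gamma_1|\le R\}.
\]
As $\cU$ is finite, it suffices to prove that $\tilde m(A)\lesssim r^{1/4}\tilde m(A')$.

For a pair $y$, let $A_y$ and $A'_y$ be the sets of times at which the flow line of $y$ visits $A$ and $A'$. They are bounded, since $Q(s)=|u'(s)\gamma_1u'(-s)|$ is proper. Each $s_0\in A_y$ is the center of a ball $J$ as in \eqref{eq:ball}. The definition of $Y^*$ gives $\vol(J\cap A'_y)\ge\frac12\vol(J)$, and \eqref{eq:good} gives $\vol(5J\cap A_y)\lesssim r^{1/4}\vol(J)$. By the Vitali covering lemma,
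\[
 \vol(A_y)\lesssim r^{1/4}\vol(A'_y).
\]
The number $\vol(A'_y)$ is finite, constant along flow lines, and positive for $y\in A$. By invariance and Fubini's theorem,
\[
 \tilde m(A)=\int_A\int_k\frac{1_{A'}(s\cdot y)}{\vol(A'_y)}\,ds\,d\tilde m(y)
 \le\int_{A'}\frac{\vol(A_y)}{\vol(A'_y)}\,d\tilde m(y)\lesssim r^{1/4}\tilde m(A'),
\]
where $0/0$ is read as $0$.
\end{proof}

\subsection{Skew stabilizers}

We quote two results. Biringer and Tamuz~\cite{BiT} proved that the modular function of an IRS is almost surely the restriction of that of the ambient group. Breuillard and Gelander~\cite[Theorem 1.8]{BG} proved that if a countable subgroup $\Delta$ of a closed subgroup $H\le GL_n(k)$ acts amenably on $H$ by translations, then $\Delta$ has a relatively open solvable subgroup.

\begin{lemma}\label{lem:skew}
Suppose that the action is ergodic and that $\Gamma_x$ is almost surely skew. Then the action is irreducible, $\Gamma_x$ is almost surely co-amenable in $G$, and $G_2$ is unimodular and non-amenable.
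\end{lemma}

\begin{proof}
Let $f$ be a bounded, strictly $G_2$-invariant Borel function. After convolving with an element of $C_c(G_1)$, we may assume that it is continuous along $G_1$-orbits. For $\gamma\in\Gamma_x$ we have $f(\gamma_1x)=f(\gamma_2^{-1}x)=f(x)$. By density $f$ is $G_1$-invariant, hence constant. So $G_2$ is ergodic, and by the same argument so is $G_1$. Theorem~\ref{thm:HT} now applies, and $N_i=G_i$ because the projections are dense.

Since $\Gamma_x$ is discrete, the modular function of $G$ is trivial on it~\cite{BiT}. So the modular function of $G_2$ is trivial on a dense subgroup.

If $G_2$ were amenable, $\Gamma_x$ would act amenably on $G/G_2=G_1$~\cite[\S4.3]{Zi}. By~\cite{BG}, the dense subgroup $\pr_1(\Gamma_x)\cong\Gamma_x$ would have a relatively open solvable subgroup. Its closure would be an open solvable subgroup of $G_1$, which is impossible.
\end{proof}

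\section{Almost invariant functions that separate points}\label{sec:separate}

In this section $G_1$ has rank one and acts ergodically on $(X,m)$, and $G_2$ is unimodular. Stabilizers play no role. We write $\pi(g)f=f(g^{-1}\,\cdot)$.

\subsection{Averages along unipotent orbits}

Let $k'=k$, unless $k$ has characteristic $2$, in which case let $k'$ be the subfield of squares. Fix a non-trivial additive character $\mathbf e$ of $k'$, and use it to identify the Pontryagin dual $\widehat W$ with $\mathrm{Hom}_{k'}(W,k')$. When $k$ is non-archimedean, $t\mapsto t^2$ carries the uniform measure on a small ball around $1$ in $k$ to the uniform measure on a ball in $k'$.

A bounded Borel function $f$ on $X$ is \emph{smooth} if it is invariant under an open subgroup of $G_1$ (for $k$ non-archimedean), or if all its derivatives along $G_1$ exist and are bounded (for $k=\R$). Smooth functions are dense in $L^2(X)$, and satisfy $|f(gx)-f(x)|\lesssim|g|$. For a Schwartz--Bruhat function $\psi$ on $W$ let
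\[
 (\psi*f)(x)=\int_W\psi(z)f(\zeta(z)x)\,dz .
\]
By \eqref{eq:conj}, this is smooth if $f$ is.

Fix an even probability density $\chi$ on the unit ball of $k$. We take it smooth if $k=\R$, and constant otherwise. For $T\in k$ with $|T|\ge1$, define the self-adjoint contraction
\[
 (A_T\varphi)(x)=\int_k\chi(s)\varphi(u(Ts)x)\,ds .
\]
We have no spectral gap for $G_1$ at our disposal. The point of the next lemma is that its exponents are nevertheless absolute.

\begin{lemma}\label{lem:decay}
Let $f=\psi*f_0$, where $f_0$ is smooth and $\widehat\psi$ is supported in a compact set $\Omega\subset\widehat W$. Fix $c,n>0$. Suppose that $z\in W$ satisfies $\|z\|\ge1$ and $|\omega(z)|\ge c\|z\|$ for all $\omega\in\Omega$. Then $\varphi(x)=f(\zeta(z)x)\overline{f(x)}$ satisfies
\[
 \|A_T\varphi\|_2^2\lesssim\|z\|^{-n}+\|z\|^4|T|^{-1/2}+|T|^{-1/8},
\]
with a constant independent of $z$ and $T$.
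\end{lemma}

\begin{proof}
Let $I=I^{-1}$ be a small compact neighborhood of $1$ in $k^\times$, independent of $z$ and $T$. If $k$ is non-archimedean, take $I$ to be a ball such that $h(I)$ fixes $f_0$ and $f$. A \emph{weight} is a smooth function supported in $I$ if $k=\R$, and a multiple of $1_I$ otherwise.

\emph{Step 1: oscillation along the torus.} We claim that for every $n$,
\begin{equation}\label{eq:osc}
 \sup_x\Big|\int b(t)\varphi(h(t)x)\,dt\Big|\lesssim\|z\|^{-n},
\end{equation}
uniformly over weights $b$ that are bounded (together with each derivative, if $k=\R$). A change of variables gives
\[
 f(\zeta(z)h(t)x)=|t|^{2\dim W}\int_W\psi(t^2y-z)f_0(h(t)\zeta(y)x)\,dy .
\]
So the integral in \eqref{eq:osc} equals $\int_W\int a_{x,y}(t)\psi(t^2y-z)\,dt\,dy$, where
\[
 a_{x,y}(t)=b(t)|t|^{2\dim W}f_0(h(t)\zeta(y)x)\overline{f(h(t)x)}
\]
is again a bounded family of weights.

Choose $c'>0$ so that $\|y-z\|\le c'\|z\|$ implies $|\omega(y)|\ge\frac c2\|z\|$ on $\Omega$. If $I$ is small enough, all other $y$ satisfy $\|t^2y-z\|\gtrsim\|y\|+\|z\|$ for $t\in I$. These contribute $O(\|z\|^{-n})$, by the rapid decay of $\psi$. For $\|y-z\|\le c'\|z\|$, Fourier inversion writes the inner integral as a bounded superposition of the integrals
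\[
 \int a_{x,y}(t)\,\mathbf e(t^2\omega(y))\,dt,\qquad\omega\in\Omega .
\]
If $k=\R$, these decay faster than any power of $\|z\|$, by integration by parts. Otherwise they vanish for large $\|z\|$, by orthogonality of characters. As these $y$ fill a set of volume $O(\|z\|^{\dim W})$, the claim follows.

\emph{Step 2: the Bruhat decomposition.} Let $\chi_2=\chi*\chi$, fix a weight $b\ge0$ of integral one, and choose $r_T\in k$ with $|r_T|\asymp|T|^{-1/2}$. The operator
\[
 E=\iint\chi_2(r)b(t)\,\pi(u^-(r_Trt))\,dr\,dt
\]
is an average of squares of self-adjoint contractions, so $0\le E\le1$. By \eqref{eq:conj}, $\|E\varphi-\varphi\|_2\lesssim\|z\|^4|T|^{-1/2}$. Put $\varphi'=A_T^2\varphi$. Since $\varphi$ is bounded independently of $z$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
 \|A_T\varphi\|_2^2=\ip{\varphi}{\varphi'}\lesssim\ip{E\varphi'}{\varphi'}^{1/2}+\|z\|^4|T|^{-1/2}.
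\end{equation}

Let $\mathrm w(r)$ be the image in $G_1$ of $\left(\begin{smallmatrix}0&-1/r\\r&0\end{smallmatrix}\right)$. Then
\[
 u^-(r)=u(1/r)\,\mathrm w(r)\,u(1/r),\qquad\mathrm w(rt)=\mathrm w(r)h(t).
\]
Moreover $\|\pi(u(s))\varphi'-\varphi'\|_2\lesssim|s/T|$. Hence, for $|r|\ge|T|^{-1/4}$ and $t\in I$,
\[
 \ip{\pi(u^-(r_Trt))\varphi'}{\varphi'}=\ip{\pi(\mathrm w(r_Tr))\pi(h(t))\varphi'}{\varphi'}+O(|T|^{-1/4}).
\]
The remaining $r$ have measure $O(|T|^{-1/4})$. Therefore
\[
 \ip{E\varphi'}{\varphi'}\lesssim\Big\|\int b(t)\pi(h(t))\varphi'\,dt\Big\|_2+|T|^{-1/4}.
\]
Finally, moving $h(t)$ past $A_T^2$ gives
\[
 \int b(t)\pi(h(t))\varphi'\,dt=\int\pi(u(Ts))\int b(t)|t|^{-2}\chi_2(s/t^2)\,\pi(h(t))\varphi\,dt\,ds .
\]
Here $s$ ranges over a bounded set. After substituting $t^{-1}$ for $t$, Step 1 shows that the inner integral is $O(\|z\|^{-2n})$. Inserting this in \eqref{eq:CS} proves the lemma.
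\end{proof}

\subsection{Separation at all scales}

Fix an admissible measure $\mu$ on $G_2$ and let $P=\pi(\mu)$. Then $0\le P\le1$, and $P$ commutes with $G_1$. For a square integrable function $F$ with values in a Hilbert space, define the \emph{energy}
\[
 \cE(F)=\ip{(1-P)F}{F}=\tfrac12\iint\|F(wx)-F(x)\|^2\,d\mu(w)\,dm(x).
\]
Note that $\cE^{1/2}$ is a seminorm, bounded by the $L^2$-norm.

\begin{proposition}\label{prop:separate}
For each $0<\theta\le1/(1000D)$ there is $N=N(G_1,\theta)\ge1$ with the following property. Suppose that the spectrum of $P$ on $L^2_0(X)$ meets $(1-\eps,1]$. Then there are Hilbert space valued Borel functions $\Phi_\delta$ on $X$, and Borel sets $X_\delta\subset X$, such that as $\delta\to0$:
\begin{enumerate}
\item the $\Phi_\delta$ are uniformly bounded, and $\|\Phi_\delta(\cdot)\|\to1$ in measure;
\item $\limsup\cE(\Phi_\delta)\le2N^2\eps$;
\item $\|\Phi_\delta(gx)-\Phi_\delta(x)\|\lesssim|g|/\delta$ for all $g\in G_1$ and $x\in X$;
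\item $m(X_\delta)\to1$, and
\[
 |\ip{\Phi_\delta(gx)}{\Phi_\delta(x)}|\le\delta^D\qquad\text{for }x\in X_\delta\text{ and }\delta^{1-\theta}\le|g|\le\delta^\theta .
\]
\end{enumerate}
\end{proposition}

The implied constants, here and in the proof, are independent of $\delta$, $g$ and $x$. They may depend on the action and on $\eps$, but $N$ may not.

\begin{proof}
\emph{Step 1: choice of frequencies.} Let $\cH\subset L^2_0(X)$ be the spectral subspace of $P$ for $(1-\eps,1]$. It is a non-zero representation of $G_1$ without invariant vectors. The spectrum of $W$ on $\cH$ spans $\widehat W$ over $k'$. Otherwise some unbounded subgroup $\zeta(k'z)$ would act trivially on $\cH$, contrary to the Howe--Moore property.

Choose a basis $\omega_1,\dots,\omega_d$ of $\widehat W$ in this spectrum, where $d=\dim_{k'}W$. There are $c>0$ and compact neighborhoods $\Omega_j$ of $\omega_j$ such that
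\begin{equation}\label{eq:basis}
 \text{for every $z\in W$ there is $j$ with }|\omega(z)|\ge c\|z\|\text{ for all }\omega\in\Omega_j .
\end{equation}
Choose $\psi_j$ with $\widehat\psi_j$ supported in $\Omega_j$ and non-zero at $\omega_j$. Convolution with $\psi_j$ preserves $\cH$ and is non-zero on it. Approximating a suitable vector of $\cH$ by a smooth function $f_j^0$, we obtain
\[
 f_j=\psi_j*f_j^0\qquad\text{with}\qquad\|f_j\|_2=1,\quad\cE(f_j)\le2\eps .
\]

\emph{Step 2: one scale.} Choose $\tau,T\in k$ with $|\tau|\asymp\delta^{-1/2}$ and $|T|\asymp\delta^{-1/16}$. With $c_i$ as in Lemma~\ref{lem:chart}, define $F^{ij}_\delta\colon X\to L^2(k,\chi\,ds)$ by
\[
 F^{ij}_\delta(x)(s)=f_j\big(u(Ts)h(\tau)c_ix\big).
\]
These functions are uniformly bounded. Since $G_1$ and $G_2$ commute, $\cE(F^{ij}_\delta)=\cE(f_j)\le2\eps$. The group $u(k)$ is ergodic, so by the mean ergodic theorem
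\[
 \|F_\delta^{ij}(x)\|^2=(A_T|f_j|^2)(h(\tau)c_ix)\longrightarrow1\qquad\text{in measure.}
\]

Let $|g|\le\delta^{3/4}$, and put $z=\tau^2\ell(c_igc_i^{-1})$ and $\sigma'=h(\tau)\sigma(c_igc_i^{-1})h(\tau)^{-1}$. As $u(Ts)$ commutes with $\zeta(z)$,
\[
 u(Ts)h(\tau)c_ig=\big(u(Ts)\sigma'u(-Ts)\big)\,\zeta(z)\,u(Ts)h(\tau)c_i .
\]
By Lemma~\ref{lem:chart} and \eqref{eq:conj}, the first factor has size $O(|T|^4|\tau||g|)$ for $|s|\le1$. Hence
\begin{equation}\label{eq:translate}
 F^{ij}_\delta(gx)(s)=f_j\big(\zeta(z)u(Ts)h(\tau)c_ix\big)+O(\delta^{-3/4}|g|).
\end{equation}
Since $\|z\|\lesssim|g|/\delta$, this shows that $F^{ij}_\delta$ satisfies (3); for $|g|\ge\delta$ that bound is trivial.

Now let $g$ lie in the annulus
\[
 \mathcal A_\delta=\{g:\delta^{1-\theta}\le|g|\le\delta^{1-2\theta}\}.
\]
By Lemma~\ref{lem:chart}(2) we can choose $i$ with $\delta^{-\theta}\lesssim\|z\|\lesssim\delta^{-2\theta}$. Then choose $j$ as in \eqref{eq:basis}, and let $\varphi=f_j(\zeta(z)\,\cdot)\overline{f_j}$. By \eqref{eq:translate},
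\[
 \ip{F^{ij}_\delta(gx)}{F^{ij}_\delta(x)}=(A_T\varphi)(h(\tau)c_ix)+O(\delta^{1/4-2\theta}).
\]
By Lemma~\ref{lem:decay} with $n\ge1/\theta$, the squared $L^2$-norm of this function is
\[
 O\big(\delta+\delta^{1/32-8\theta}+\delta^{1/128}+\delta^{1/2-4\theta}\big)=O(\delta^{1/128}).
\]
The inner products of $F_\delta=\bigotimes_{i,j}F^{ij}_\delta$ are the products of those of its bounded factors. Thus
\[
 \int|\ip{F_\delta(gx)}{F_\delta(x)}|^2\,dm(x)\lesssim\delta^{1/128}\qquad\text{for every }g\in\mathcal A_\delta .
\]

Cover $\mathcal A_\delta$ by $O(\delta^{-4\theta D})$ sets $B_{\delta^{1+2\theta}}\,g_0$ with $g_0\in\mathcal A_\delta$. By Chebyshev's inequality, outside a set of $x$ of measure $O(\delta^{1/128-2\theta-4\theta D})=o(1)$, we have $|\ip{F_\delta(g_0x)}{F_\delta(x)}|\le\delta^\theta/2$ for all these $g_0$. By the Lipschitz bound, replacing $g_0$ with a point of $B_{\delta^{1+2\theta}}\,g_0$ changes the inner product by $O(\delta^{2\theta})$. So, on a set of $x$ of measure $1-o(1)$,
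\begin{equation}\label{eq:onescale}
 |\ip{F_\delta(gx)}{F_\delta(x)}|\le\delta^\theta\qquad\text{for all }g\in\mathcal A_\delta .
\end{equation}

\emph{Step 3: all scales.} Let $\kappa=(1-2\theta)/(1-\theta)$ and $\delta_l=\delta^{\kappa^l}$. Choose integers $L$ and $q$, depending only on $\theta$ and $D$, with $\kappa^L\le\theta$ and $q\theta\kappa^L\ge D+1$. Define
\[
 \Phi_\delta=\big(F_{\delta_0}\otimes\cdots\otimes F_{\delta_L}\big)^{\otimes q}.
\]
This is a tensor product of $N=q(L+1)pd$ functions $F^{ij}_{\delta_l}$, and $N$ depends only on $G_1$ and $\theta$. Properties (1) and (3) are inherited from the factors.

Let $X_\delta$ be the set on which \eqref{eq:onescale} holds at each of the scales $\delta_0,\dots,\delta_L$. Since $\delta_{l+1}^{1-\theta}=\delta_l^{1-2\theta}$, the annuli $\mathcal A_{\delta_l}$ cover the range $\delta^{1-\theta}\le|g|\le\delta^\theta$. In that range the inner product in (4) is therefore $O(\delta^{q\theta\kappa^L})=O(\delta^{D+1})$, which gives (4).

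Outside a set of pairs $(w,x)$ of measure $o(1)$, all factors have norm $1+o(1)$ at both $x$ and $wx$. For such pairs, $\|\Phi_\delta(wx)-\Phi_\delta(x)\|$ is at most $1+o(1)$ times the sum of the corresponding differences for the $N$ factors. The other pairs contribute $o(1)$ to the energy, by uniform boundedness. Hence $\cE(\Phi_\delta)^{1/2}\le N\sqrt{2\eps}+o(1)$, which is (2).
\end{proof}

\section{Spectral gap and transitivity}\label{sec:gap}

In this section $G\curvearrowright(X,m)$ is an ergodic pmp action with skew stabilizers, so that Lemmas~\ref{lem:discrete}, \ref{lem:count} and~\ref{lem:skew} apply.

\subsection{The orbit relation}

As $G$ is unimodular and the stabilizers are discrete, Haar measure on $G$ induces a canonical invariant measure $dy$ on each orbit. Equip
\[
 \widehat X=\{(x,y):y\in Gx\}
\]
with the measure $dy\,dm(x)$. The group $G$ acts on the second coordinate, preserving this measure, and
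\[
 L^2(\widehat X)=\int^\oplus L^2(G/\Gamma_x)\,dm(x).
\]
We define $P$ and $\cE$ on $\widehat X$ as before, and regard functions on $X$ as functions of $y$.

For compact $C\subset G$ let $\widehat C=\{(x,y):y\in Cx\}$. For every Borel function $\phi\ge0$ on $X$,
\begin{equation}\label{eq:push}
 \int_{\widehat C}\phi(y)\le\int_X\int_C\phi(gx)\,dg\,dm(x)=\vol(C)\int_X\phi\,dm .
\end{equation}
Call $\xi\in L^2(\widehat X)$ \emph{tame} if it is bounded and supported on some $\widehat C$. Tame vectors are dense. By \eqref{eq:push}, for tame $\xi$ the push-forward of the measure $|\xi|^2$ under $(x,y)\mapsto y$ has a bounded density with respect to $m$. We denote the essential supremum of this density by $\Lambda(\xi)$.

By co-amenability, an admissible measure on $G_1$ or on $G_2$ has norm one on almost every $L^2(G/\Gamma_x)$, and hence on $L^2(\widehat X)$. So for any such measure,
\begin{equation}\label{eq:tame}
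 \text{there are tame unit vectors of arbitrarily small energy.}
\end{equation}

\subsection{Return probabilities}

The following is a quantitative form of Theorem~\ref{thm:gap}.

\begin{proposition}\label{prop:gap}
Suppose that $G_1$ has rank one, and let $0<\rho<1$. There is $\eta=\eta(G_1,\rho)>0$ with the following property. Let $\mu$ be an admissible measure on $G_2$ of norm at most $\rho$ on $L^2(G_2)$, and let $\xi\in L^2(\widehat X)$ be a tame unit vector with $\cE(\xi)\le\eta$. Then $P$ has norm at most $1-\eta/\Lambda(\xi)$ on $L^2_0(X)$.
\end{proposition}

\begin{proof}
Let $a=\min(2\log(1/\rho),1/4)$. Fix $\theta\le1/(1000D)$ with $3\theta D<a/2$, and $0<\eta_0<1$ with $(1-\eta_0)^2>e^{-a/2}$. Let $N=N(G_1,\theta)$, and set $\eta=\eta_0/(100N^2)$.

Suppose that the conclusion fails. Apply Proposition~\ref{prop:separate} with $\eps=\eta/\Lambda(\xi)$ to get $\Phi_\delta$ and $X_\delta$. Let $\xi$ be supported on $\widehat C$, where $C=C_1\times C_2$. Implied constants below are independent of $\delta$.

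Let $C_\mu=\supp\mu$, and let $Y$ be the set of $x$ for which $\Gamma_x$ has at most $M$ elements in $B_R^2\times C_\mu^2$. By discreteness and \eqref{eq:max}, we may fix $M$ so large that $\Lambda(\xi)\,m(X\setminus Y^*)<\eta$. Put
\[
 Z=X_\delta\cap Y^*,\qquad v(x,y)=1_Z(y)\,\xi(x,y)\,\Phi_\delta(y),\qquad n=\lceil\log(1/\delta)\rceil .
\]
Let $\beta$ be the uniform probability density on $B_{\delta^{1+\theta}}$, and let $S=\pi(\beta)$. We estimate $\ip{P^nSv}{Sv}$ from both sides.

\emph{Lower bound.} We have
\[
 \|(\xi\Phi_\delta)(x,wy)-(\xi\Phi_\delta)(x,y)\|\le|\xi(x,wy)-\xi(x,y)|\,\|\Phi_\delta(wy)\|+|\xi(x,y)|\,\|\Phi_\delta(wy)-\Phi_\delta(y)\| .
\]
Properties (1) and (2) of $\Phi_\delta$ thus give $\|\xi\Phi_\delta\|_2\to1$ and
\[
 \limsup\cE(\xi\Phi_\delta)^{1/2}\le\cE(\xi)^{1/2}+\big(2N^2\eps\Lambda(\xi)\big)^{1/2}\le3N\sqrt\eta .
\]
By (1), (3) and the continuity of $g\mapsto\pi(g)\xi$, we have $\|S(\xi\Phi_\delta)-\xi\Phi_\delta\|_2\to0$. By the choice of $M$, $\limsup\|v-\xi\Phi_\delta\|_2\le\sqrt\eta$. So for small $\delta$,
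\[
 \|Sv\|_2\ge\tfrac12,\qquad\cE(Sv)\le25N^2\eta\le\eta_0\|Sv\|_2^2 .
\]
Since $P\ge0$, Jensen's inequality for the spectral measure of $Sv$ yields
\begin{equation}\label{eq:lower}
 \ip{P^nSv}{Sv}\ge\tfrac14(1-\eta_0)^n .
\end{equation}

\emph{Upper bound.} Identify $\mu$ with its density, and consider the symmetric function $\kappa=\beta^{*2}\otimes\mu^{*n}$ on $G$. On each orbit, $SP^nS=\pi(\kappa)$ is the integral operator with kernel
\[
 \mathsf K(y,y')=\sum_{g:\,gy=y'}\kappa(g).
\]
As $\xi$ is bounded, the Cauchy--Schwarz inequality gives $\ip{P^nSv}{Sv}^2\lesssim I_1I_2$, where
\begin{align*}
 I_1&=\int_X\int_{Cx\cap Z}\int_{Gx}\mathsf K(y,y')^2\,dy'\,dy\,dm(x),\\
 I_2&=\int_X\int_{Cx}\int_{Cx\cap Z}|\ip{\Phi_\delta(y)}{\Phi_\delta(y')}|^2\,dy'\,dy\,dm(x).
\end{align*}
Write $V=\vol(B_{\delta^{1+\theta}})$.

We first bound $I_1$. For small $\delta$, the function $\beta^{*4}$ is at most $1/V$ and is supported in $B_\delta$. Hence
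\[
 \int_{Gy}\mathsf K(y,y')^2\,dy'=\sum_{\gamma\in\Gamma_y}(\kappa*\kappa)(\gamma)\le\frac1V\sum_{\gamma\in\Gamma_y,\ |\gamma_1|\le\delta}\mu^{*2n}(\gamma_2).
\]
The only term with $\gamma_1=e$ is $\mu^{*2n}(e)\lesssim\rho^{2n}$. For $y\in Y$ and any $w\in G_2$, the set $B_R\times wC_\mu$ contains at most $M$ elements of $\Gamma_y$. Since $\mu^{*2n}$ is an average of left translates of $\mu$,
\[
 \sum_{\gamma\in\Gamma_y,\ |\gamma_1|\le R}\mu^{*2n}(\gamma_2)\le M\|\mu\|_\infty\qquad(y\in Y).
\]
Now \eqref{eq:push} and Lemma~\ref{lem:count} give
\begin{equation}\label{eq:I1}
 I_1\lesssim V^{-1}(\rho^{2n}+\delta^{1/4})\lesssim V^{-1}\delta^a .
\end{equation}

To bound $I_2$, partition $C_1$ into $O(\delta^{-\theta D})$ Borel sets $E$ such that $|g'g^{-1}|\le\delta^\theta$ for all $g,g'\in E$. Fix $x\in X$, $w\in C_2$ and such a set $E$, and let $E'=\{g\in E:gwx\in Z\}$. By property (4), the Gram kernel
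\[
 \ip{\Phi_\delta(g'wx)}{\Phi_\delta(gwx)},\qquad g,g'\in E',
\]
is at most $\delta^D$ in absolute value unless $|g'g^{-1}|<\delta^{1-\theta}$, and it is always $O(1)$. By the Schur test and \eqref{eq:vol}, it defines an operator on $L^2(E')$ of norm
\[
 O\big(\vol(B_{\delta^{1-\theta}})+\delta^D\big)=O(\delta^{-2\theta D}V).
\]
The norm of the Gram operator is the best constant in Bessel's inequality. So for every $y$,
\[
 \int_{E'}|\ip{\Phi_\delta(y)}{\Phi_\delta(gwx)}|^2\,dg\lesssim\delta^{-2\theta D}V .
\]
Summing over $E$ and integrating over $w$, $y$ and $x$, we get
\begin{equation}\label{eq:I2}
 I_2\lesssim\delta^{-3\theta D}V .
\end{equation}

Together, \eqref{eq:lower}, \eqref{eq:I1} and \eqref{eq:I2} give $(1-\eta_0)^{2n}\lesssim\delta^{a-3\theta D}$. But $(1-\eta_0)^{2n}\gtrsim\delta^{a/2}$ and $a-3\theta D>a/2$. Letting $\delta\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
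By Lemma~\ref{lem:skew}, $G_2$ is non-amenable. So it has a non-amenable compactly generated open subgroup, and by Kesten's criterion~\cite[Appendix G]{BHV} some admissible $\mu$ has norm less than one on $L^2(G_2)$. By \eqref{eq:tame} and Proposition~\ref{prop:gap}, $\mu$ has norm less than one on $L^2_0(X)$.
\end{proof}

\subsection{From spectral gap to transitivity}

It remains to observe that co-amenable stabilizers and a spectral gap can coexist only in a transitive action. This step parallels the use of property (T) in~\cite{SZ,HT,Cr}.

\begin{theorem}\label{thm:skew}
Let $G_1$ be a simple algebraic group and let $G_2$ be lcsc. An ergodic pmp action of $G_1\times G_2$ with skew stabilizers is essentially transitive, and its stabilizers are lattices.
\end{theorem}

\begin{proof}
Some admissible measure, on one of the two factors, has norm less than one on $L^2_0(X)$. In rank one this was just proved. In higher rank it follows from property (T) and the ergodicity of $G_1$. Let $\cE$ be the energy associated with this measure.

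Suppose that the action is not essentially transitive, so that all orbits are null. We may assume that $X$ is a compact metric space and that the action is continuous~\cite{Va}. Given $0<\eta<1$, use \eqref{eq:tame} to find a unit vector $\xi$, supported on some $\widehat C$, with $\cE(\xi)\le\eta$.

Each set $Cx$ is compact and null, so $x$ has a compact neighborhood $A$ with $m(CA)\le\eta$. Hence $X$ has a finite Borel partition into subsets of such neighborhoods. Cutting $\xi$ according to the part containing the first coordinate splits both $\|\xi\|_2^2$ and $\cE(\xi)$ additively. So one of the pieces, once normalized, is a unit vector $\xi'$ with $\cE(\xi')\le\eta$.

Let $f^2$, with $f\ge0$, be the density of the push-forward of $|\xi'|^2$ under $(x,y)\mapsto y$. Then $\|f\|_2=1$. By the Cauchy--Schwarz inequality on the fibers of this map, $\ip{\pi(g)f}{f}\ge|\ip{\pi(g)\xi'}{\xi'}|$ for all $g\in G$, and so $\cE(f)\le\eta$. Since $f$ is supported on a set of measure at most $\eta$, we have $(\int f\,dm)^2\le\eta$. Thus $f-\int f\,dm$ lies in $L_0^2(X)$, has energy at most $\eta$, and has squared norm at least $1-\eta$. For small $\eta$ this contradicts the spectral gap.

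So $m$ is an invariant probability measure on a single orbit $G/\Gamma_x$. By Lemma~\ref{lem:discrete}, $\Gamma_x$ is a lattice.
\end{proof}

\section{Proofs of the main theorems and corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
The subgroups $K\cap G_i$ and $N_i=\overline{\pr_i(K)}$ are unchanged when $K$ is conjugated by the other factor. By irreducibility they are almost surely constant, and hence normal in $G_i$. Let $M=K\cap G_2$. If $K$ contains $G_1$, or if $N_1$ is trivial, then $K=N_1\times N_2$.

Otherwise, since $G_1$ is simple, $K\cap G_1=\{e\}$ and $N_1=G_1$. Then $K/M$ is an ergodic skew IRS of $G_1\times(N_2/M)$. It is the stabilizer IRS of a pmp action of this group~\cite[\S2]{ABB}, which we may replace by an ergodic component. By Theorem~\ref{thm:skew}, $K/M$ is a lattice. In particular $K$ is co-finite in $G_1\times N_2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:product}]
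Let $K$ be the stabilizer IRS, and keep the notation of the previous proof. The constant subgroups $K\cap G_i$ act trivially, so by faithfulness they are trivial. If $N_1$ is trivial, then so is $K$, and the action is essentially free. Otherwise $G_1\times N_2$ acts ergodically, with skew stabilizers $K$. By Theorem~\ref{thm:skew} this subgroup acts essentially transitively and $K$ is discrete. Hence $G$ acts essentially transitively, and $K$ is a lattice in $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lie} and of Corollaries~\ref{cor:SZ} and~\ref{cor:local}]
A simple Lie group of higher rank has property (T) and is covered by~\cite{SZ}. In all other cases $G$ has finite center $Z$ and is generated by commuting perfect normal subgroups $S_1,\dots,S_n$, with $n\ge2$. The quotient $\bar G=G/Z$ is the direct product of their images $\bar S_i$, which are simple algebraic groups.

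Let $K$ be an irreducible IRS of $G$. Apply Theorem~\ref{thm:product} to $\bar K=KZ/Z$, with $G_1=\bar S_1$ and $G_2=\bar S_2\times\dots\times\bar S_n$. The closed normal subgroups of $\bar G$ are its subproducts, so there are three possibilities.
\begin{enumerate}
\item The group $N_1\times N_2$ omits some $\bar S_i$. Then $S_i$ centralizes $K$.
\item The group $\bar K$ contains some fixed $\bar S_i$. Then $S_i=[S_i,S_i]\le[KZ,KZ]\le K$.
\item The group $\bar K$ is a lattice in $\bar G$. Then $K$ is a lattice in $G$.
\end{enumerate}
In the first two cases $S_i$ acts both trivially and ergodically on the law of $K$, so $K$ is a fixed normal subgroup. This proves the statements about IRSs.

Now let $K$ be the stabilizer IRS of a faithful irreducible action. If $K$ is a fixed normal subgroup, it is trivial, and the action is essentially free. If $K$ is a lattice, then almost every orbit carries an invariant probability measure. By the uniqueness of the ergodic decomposition, the action is then essentially transitive (see~\cite[\S5]{HT}).
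\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $X=G/\Gamma$. Then $\widehat X=X\times X$ has finite measure, and the constant unit vector has energy zero. Let $\xi$ be the normalized indicator function of $\widehat C$. For a large enough compact set $C$ we have $\cE(\xi)\le\eta(G_1,\rho)$ and $\Lambda(\xi)\le2$. By Proposition~\ref{prop:gap}, we may take $\eps_0=\eta(G_1,\rho)/2$.
\end{proof}

\end{document}
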